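\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fd{\mathfrak d}
\def\fe{\mathfrak e}\def\fg{\mathfrak g}\def\fl{\mathfrak l}\def\fm{\mathfrak m}
\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fz{\mathfrak z}
\def\fA{\mathfrak A}\def\fB{\mathfrak B}\def\fD{\mathfrak D}\def\fM{\mathfrak M}
\def\cO{\mathcal O}\def\cU{\mathcal U}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cV{\mathcal V}\def\cZ{\mathcal Z}\def\cE{\mathcal E}\def\cD{\mathcal D}
\def\ve{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\leg#1#2{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spin}{spin}

\title{Prime Spins with a Saving of Order $1/n$}
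\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field of degree $n$ with an automorphism of order at least
three. We prove that the sum of the associated spins over primes of norm up to
$x$ is $O(x^{1-1/(7500n)})$. The theorem of Friedlander, Iwaniec, Mazur and Rubin
saves less than $1/(12n^3)$ in the exponent, and for $n\ge4$ it assumes a
conjecture on short character sums. We assume nothing. The short sums are treated
collectively, as the edges of a graph, and Weil's bound is applied along walks
whose length does not depend on the degree.
\end{abstract}

\section{Introduction}

Whether a prime of a number field is a square modulo one of its own conjugates is
a natural question on the splitting of primes, and one to which the Chebotarev
theorem does not in general apply. Friedlander, Iwaniec, Mazur and Rubin
\cite{FIMR} were led to it by Selmer groups of quadratic twists, and they attacked
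it with congruence sums and bilinear forms. Our subject is the size of the saving
in their main theorem.

Let $K$ be a number field of degree $n$, with ring of integers $\cO$ and unit
group $\cU$, and let $\sigma$ be an automorphism of $K$. For $\alpha\in\cO$ odd
and totally positive ($\alpha\succ0$, no condition if $K$ has no real place) put
\begin{equation}
s(\alpha)=\leg{\alpha}{\alpha^\sigma},
\end{equation}
the quadratic residue symbol of $K$. Put $s(\alpha)=0$ for all other $\alpha$.
This is unchanged when $\alpha$ is multiplied by an element of $\cU^2$. If $K$ is
totally real and its totally positive units are squares, then $s$ defines a
function $\spin(\fa)$ of odd principal ideals. Suppose also that $K/\mathbb Q$ is
cyclic of degree $n\ge3$, generated by $\sigma$. Theorems 1.1 and 1.2 of
\cite{FIMR} assert that
\begin{equation}\label{main}
\sum_{\substack{\fp\ \mathrm{principal}\\ N\fp\le x}}\spin(\fp)\ll x^{1-\nu+\ve},
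\end{equation}
even if $\fp$ is required to have a totally positive generator in a fixed residue
class, with
\begin{equation}\label{old}
\nu=\frac{\delta}{2n(12n+1)},\qquad \delta\le\frac2n .
\end{equation}
Here $\delta$ comes from their Conjecture $C_n$: a real non-principal character of
modulus at most $Q$ should have sum $O(Q^{(1-\delta)/n+\ve})$ over every interval
of length at most $Q^{1/n}$. The bound of Burgess \cite{Bu} gives $C_3$, and so
$\nu=1/10656$ for cubic fields. For $n\ge4$ the conjecture is open.

Koymans and Milovic \cite{KM2} extended the theorem to arbitrary Galois groups and
to products of spins, under conjectures of the same kind. For one spin their
exponent is $\delta/(54n(12n+1))$. Certain symbols in small degree have been
treated unconditionally, as in \cite{KM1}, while recent applications in higher
degree such as \cite{FU} still assume the conjecture.

\begin{theo}\label{T1}
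Let $K$ be a number field of degree $n$ and $\sigma$ an automorphism of order at
least three. Let $\psi:\cO\to\mathbb C$ be periodic modulo a non-zero ideal and
invariant under multiplication by $\cU^2$. Then
\[
\sum_{N\pi\le x}\psi(\pi)s(\pi)\ll x^{1-\frac1{7500n}},
\]
where $\pi$ runs over totally positive prime elements modulo $\cU^2$. The implied
constant depends on $K$ and $\psi$.
\end{theo}

\begin{cor}\label{C1}
For the fields of \cite{FIMR} the bound \eqref{main}, with or without the
congruence condition, holds unconditionally with $\nu=1/(7500n)$ for every
$n\ge3$. For $n=3$ it holds with $\nu=1/1440$.
\end{cor}

Thus the conjecture is removed and, at the same time, the order of the exponent
rises from $n^{-3}$ to $n^{-1}$. For $n\ge25$ our exponent exceeds every value
allowed by \eqref{old}; for $4\le n\le24$ the conditional value could be the
larger. The order $1/n$ is what one would obtain for the congruence sums from
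square-root cancellation in each of the short character sums. We do not reach an
exponent independent of $n$, and we do not treat products of spins; see
Section~\ref{S8}.

Theorem~\ref{T1} rests on the following estimate over integers. We write
$e(t)=e^{2\pi it}$ and identify $K\otimes\mathbb R$ with $\mathbb R^n$.

\begin{theo}\label{T2}
Let $K$ and $\sigma$ be as in Theorem~\ref{T1}. Let $\cK$ be a bounded set of
totally positive points of $K\otimes\mathbb R$ whose boundary is covered by
finitely many Lipschitz images of $[0,1]^{n-1}$. Then, uniformly for
$\theta\in\mathbb R^n$ and $X\ge1$,
\[
\sum_{\alpha\in\cO\cap X\cK}s(\alpha)e(\theta\cdot\alpha)\ll X^{n-\frac1{1456}+\ve}.
\]
\end{theo}

Here is the idea. On a segment $\alpha+t\lambda$, $1\le t\le H$, the spin is
essentially the character $\bigl(\frac{\xi+t}{\Delta}\bigr)$, where
$\xi=\alpha/\lambda$ and $\Delta=\alpha\lambda^\sigma-\alpha^\sigma\lambda$. We
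let the direction $\lambda$ vary, and we use only segments for which $\Delta$ has
the shape $\fz^2\fd_1\fe\fd_2$ with factors of prescribed sizes. The character
does not see the square, and as a result the segments outnumber the moduli by a
fixed power of $X^n$. Regard a segment as an edge from the vertex
$(\fd_1,\xi\bmod\fd_1)$ to the vertex $(\fd_2,\xi\bmod\fd_2)$, with the label
$(\fe,\xi\bmod\fe)$. Because of the surplus, the labels at a typical vertex are
spread over a large share of their possible values. If many segments showed no
cancellation then, multiplying along a walk, we would find that a product of many
independent characters $\bigl(\frac{b+t}{\fe}\bigr)$ often correlates with a
function determined by the two ends of the walk. Weil's bound forbids this
once the walk has $300$ steps, whatever the degree.

The passage from spins to characters on lines, for $\lambda=1$, is from
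\cite{FIMR}, as is the scheme that leads to primes. The use of Weil's bound
through a high moment is Burgess's. Multiplying approximate relations along paths
in a graph is an idea that appears, in a different setting, in the work of
Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}. Our bilinear estimate is a smoothed
form of the one in \cite{FIMR}; for the residue symbol itself, savings independent
of the degree are known from the large sieve of Goldmakher and Louvel \cite{GL}.

Section~\ref{S2} contains the algebraic preparation. In Section~\ref{S3} we show
that the chosen segments cover the integers evenly, and in Section~\ref{S4} that
their residues are well spread. Section~\ref{S5} treats the walks, and
Section~\ref{S6} assembles the proof of Theorem~\ref{T2}. We pass to primes in
Section~\ref{S7} and close with two open questions.

\section{Lattices and the Spin along a Line}\label{S2}

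From now on $\sigma$ has order at least three. As in \cite{FIMR} we write
$\alpha'=\alpha^\sigma$ and $\alpha^-=\alpha^{\sigma^{-1}}$, and likewise for
ideals. We also put $\fa^*=\fa\cap\fa^-$. A prime ideal is called \emph{split} if
it is odd, of degree one and unramified over $\mathbb Q$. The orbit of a split
prime under $\sigma$ has at least three members. Implied constants may depend on
$K$, on $\ve$ and on the fixed data of the theorems, and $\ve$ may change from
line to line.

We give $K\otimes\mathbb R$ the norm $|\alpha|^2=\sum_\iota|\iota(\alpha)|^2$, the
sum being over the $n$ embeddings, and we denote the dual of a lattice $\Lambda$
by $\Lambda^\vee$. All successive minima of an ideal $\fa$ are
$\asymp(N\fa)^{1/n}$. We use two consequences freely. First, $\fa$ has
$O(R^n/N\fa)$ non-zero points with $|\alpha|\le R$. Secondly, if
$\fa\subset\Lambda\subset\cO$ and $N\fa\ll R^n$, then $\Lambda$ has a basis of
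vectors of length $O(R)$, and it has $O(R^n/[\cO:\Lambda])$ points in a ball of
radius $R$.

For $\alpha,\lambda\in\cO$ with $\lambda\ne0$ let
\[
\Delta(\alpha,\lambda)=\alpha\lambda'-\alpha'\lambda .
\]
This is unchanged by $\alpha\mapsto\alpha+\lambda$, and
$\Delta(\lambda\beta,\lambda)=\lambda\lambda'(\beta-\beta')$. It vanishes only on
$\lambda K^\sigma$, a subspace of dimension at most $n/3$. Hence, uniformly in
$\lambda$ and $R\ge1$,
\begin{equation}\label{ker}
\#\{\alpha\in\cO:\ |\alpha|\le R,\ \Delta(\alpha,\lambda)=0\}\ll R^{n/3}.
\end{equation}

\begin{lem}\label{index}
Let $\fm$ be a product of powers of split primes, coprime with $\lambda\lambda'$,
which involves at most two primes from each orbit of $\sigma$. Then
$\{\alpha\in\cO:\fm\mid\Delta(\alpha,\lambda)\}$ has index $N\fm$ in $\cO$ and
contains $\fm^*$.
\end{lem}

\begin{proof}
The inclusion is clear. For the index it suffices to show that
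$\beta\mapsto\beta-\beta'$ maps $\cO$ onto $\cO/\fm$. The class of $\beta-\beta'$
modulo $\fp^j$ involves only the classes of $\beta$ modulo $\fp^j$ and
$(\fp^-)^j$. Each orbit has a prime not dividing $\fm$. Going round the orbit from
that prime, we solve the congruences one at a time by the Chinese Remainder
Theorem.
\end{proof}

For any ideal $\fd$ let $\cO_\fd=\{\beta\in\cO:\fd\mid\beta-\beta'\}$. It contains
$\fd^*$.

\begin{lem}\label{dens}
For $D\ge1$ we have $\sum_{N\fd\le D}[\cO:\cO_\fd]^{-1}\ll D^\ve$.
\end{lem}

\begin{proof}
By the pigeonhole principle $\cO_\fd$ has $\gg D^n/[\cO:\cO_\fd]$ points with
$|\beta|\le D$. The sum of these counts over $\fd$ is
$O(D^{n+\ve}+D^{1+n/3})$, by the divisor bound and \eqref{ker}.
\end{proof}

\begin{lem}\label{line}
Suppose $\Delta=\Delta(\alpha,\lambda)\ne0$. Let $\fD$ be the largest divisor of
$(\Delta)$ coprime with $2\lambda\lambda'$, let $\xi=\alpha/\lambda$, and let
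$\ell$ be the norm of the ideal $\fl=(\alpha,\lambda)$. There is a function
$g:\mathbb Z\to\{0,\pm1\}$ of period $8\ell$ such that
\[
s(\alpha+t\lambda)=g(t)\leg{\xi+t}{\fD}
\qquad\text{whenever }t\in\mathbb Z,\ \alpha+t\lambda\succ0 .
\]
\end{lem}

\begin{proof}
Put $a=\alpha+t\lambda$ and $b=a'$, so that $a\lambda'-b\lambda=\Delta$. Since
$b\succ0$, the product of the Hilbert symbols $(\Delta\lambda',b)_\fp$ over the
finite primes is $1$. Hence $s(a)=\prod_\fp h_\fp$, where
\[
h_\fp=\leg a\fp^{\ord_\fp b}(\Delta\lambda',b)_\fp\quad(\fp\nmid2),\qquad
h_\fp=\mathbf 1_{\fp\nmid b}\,(\Delta\lambda',b)_\fp\quad(\fp\mid2),
\]
with $0^0=1$. For $\fp\mid2$ the factor $h_\fp$ depends only on $t$ modulo $8$,
because $\fp$-adic units congruent to $1$ modulo $8$ are squares.

Let $\fp$ be odd. If $\fp$ divides both $a$ and $b$, then $h_\fp=0$. If
$\fp\nmid b$, then
\begin{equation}\label{hb}
h_\fp=\leg b\fp^{\ord_\fp(\Delta\lambda')}.
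\end{equation}
If $\fp\nmid a$, then $h_\fp=(a\Delta\lambda',b)_\fp$. The relation
$(u,1-u)_\fp=1$ with $u=a\lambda'/\Delta$ gives
$(a\Delta\lambda',-b\Delta\lambda)_\fp=1$, and so
\begin{equation}\label{ha}
h_\fp=(\Delta\lambda',-\Delta\lambda)_\fp\leg a\fp^{\ord_\fp(\Delta\lambda)}.
\end{equation}
In every case $h_\fp$ depends only on $t$ modulo $\fp$.

If $\fp\nmid\Delta\lambda\lambda'$, then one of \eqref{hb}, \eqref{ha} applies and
$h_\fp=1$. If $\fp\mid\fD$, then $a\equiv\lambda(\xi+t)$ and
$b\equiv\lambda'(\xi+t)$ modulo $\fp$, so $h_\fp$ is a constant sign times
$\bigl(\frac{\xi+t}{\fp}\bigr)^{\ord_\fp\Delta}$. If $\fp\mid\lambda\lambda'$ and
$\fp\nmid\fl\fl'$, then one of $a,b$ is congruent to a unit independent of $t$, so
$h_\fp$ is constant. The remaining primes divide $\fl\fl'$, hence $\ell$.
\end{proof}

\section{Covering by Segments}\label{S3}

Let $X$ be large. Through Section~\ref{S6} we use the parameters
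\begin{equation}
w=X^{1/56},\qquad Y=w^5,\qquad H=\lfloor w^{50}\rfloor,\qquad Z=w^n,
\end{equation}
so that $X^n=Z^{56}$ and $Y^n=Z^5$. Let $\cZ$ contain one split prime of each norm
in $(Z,2Z]$ that occurs. Let $\cE$ and $\cD$ be the sets of split primes with
norms in $(2Z,4Z]$ and $(Z^{29},2Z^{29}]$. By the Prime Ideal Theorem
$|\cZ|\asymp|\cE|\asymp Z/\log Z$ and $|\cD|\asymp Z^{29}/\log Z$.

A \emph{direction} for $\fz\in\cZ$ is an integer $\lambda$ coprime with
$\fz\fz^-$ such that $Y\le|\iota(\lambda)|\le2Y$ for every embedding $\iota$. By a
\emph{triple} we mean $(\fz,\lambda,\alpha)$, where $\fz\in\cZ$, $\lambda$ is a
direction for $\fz$, and
\[
\alpha\in\cO,\qquad|\alpha|\le2X,\qquad\fz^2\mid\Delta(\alpha,\lambda)\ne0 .
\]
There are $O(Z\cdot Z^5\cdot Z^{54})=O(Z^{60})$ triples, whereas
$\Delta/\fz^2$ has norm $O(Z^{59})$. This is the surplus mentioned in the
introduction. A triple is \emph{factorable} if $\fd\fe\mid\Delta(\alpha,\lambda)$
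for some $\fd\in\cD$ and $\fe\in\cE$ coprime with $\lambda\lambda'$.

\begin{prop}\label{cover}
Let $f:\cO\to\mathbb C$ satisfy $|f|\le1$ and be supported on the $\alpha$ with
$|\alpha|\le X$ and $(\alpha,\alpha')=1$. Then
\[
X^{-n}\Bigl|\sum_\alpha f(\alpha)\Bigr|\ll X^\ve\Bigl(w^{-1/2}+Z^{-60}
\sum_{\substack{(\fz,\lambda,\alpha)\\ \mathrm{factorable}}}
\Bigl|\frac1H\sum_{t=1}^Hf(\alpha+t\lambda)\Bigr|\Bigr).
\]
\end{prop}

Fix $\fz\in\cZ$ and $u\in(\cO/\fz^2)^\times$, and consider the lattice
\[
\Lambda=\Lambda(u)=\{\alpha\in\cO:\ \alpha\equiv u\alpha'\bmod\fz^2\}.
\]
It has index $(N\fz)^2$ and contains $(\fz\fz^-)^2$. So it has a basis of vectors
of length $O(w^4)$, and the non-zero vectors of $\Lambda^\vee$ have length
$\gg w^{-4}$. The set $\cL$ of directions lying in $\Lambda$ has $\asymp Z^3$
elements, and for each $\lambda\in\cL$ we have
$\Lambda=\{\alpha:\fz^2\mid\Delta(\alpha,\lambda)\}$.

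Write $\|\theta\|$ for the distance from $\theta$ to $\Lambda^\vee$, and define
\[
\fM=\{\theta\in\mathbb R^n/\Lambda^\vee:\ \|r\theta\|\le w^2/X
\text{ for some integer }1\le r\le w\}.
\]
Multiplication by $r$ preserves the Haar probability measure, so $\fM$ has measure
$O(wZ^{-52})$. Let $T=\lfloor X/(2nY)\rfloor$ and
$D_\lambda(\theta)=T^{-1}\sum_{t=1}^Te(t\theta\cdot\lambda)$.

\begin{lem}\label{minor}
For $\theta\notin\fM$ we have
$|\cL|^{-1}\sum_{\lambda\in\cL}|D_\lambda(\theta)|^2\ll w^{-1}$.
\end{lem}

\begin{proof}
Majorize the sum by one over $\Lambda$ with the weight $\Psi(\lambda/Y)$, where
$\Psi$ is a non-negative Schwartz function, at least $1$ on the ball of radius
$2n$, with $\widehat\Psi$ supported in the unit ball. On opening the square and
applying Poisson summation we get the bound $O(J/T)$, where $J$ is the number of
integers $|h|<T$ with $\|h\theta\|\le1/Y$.

If no two such $h$ differ by at most $w$, then $J\ll T/w$. Otherwise there is
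$1\le r\le w$ with $r\theta\equiv\zeta\bmod\Lambda^\vee$ and
$|\zeta|=\|r\theta\|\le2/Y$. Here $|\zeta|>w^2/X$, since $\theta\notin\fM$. As $h$
runs through a class modulo $r$, the point $h\theta$ advances modulo
$\Lambda^\vee$ in steps $\zeta$ along a segment of length $O(T|\zeta|/r)$. This
segment meets $O(1+w^4T|\zeta|/r)$ of the balls of radius $1/Y$ centred on
$\Lambda^\vee$, and each ball contains $O(1/(Y|\zeta|))$ of the points. Hence
\[
J\ll\frac r{Y|\zeta|}+\frac{w^4T}Y\ll\frac Tw.\qedhere
\]
\end{proof}

For $\lambda\in\cL$, and for $\fc=\fd\fe$ with $\fd\in\cD$, $\fe\in\cE$ coprime
with $\lambda\lambda'$, let
$\Gamma_\fc=\{\alpha\in\Lambda:\fc\mid\Delta(\alpha,\lambda)\}$. By
Lemma~\ref{index} it has index $N\fc\asymp Z^{30}$ in $\Lambda$. Call $\fc$
\emph{good} if $\Gamma_\fc^\vee$ has no non-zero vector of length at most
$w^{-49}$.

\begin{lem}\label{good}
For each $\lambda\in\cL$ the number of good $\fc$ is $\gg Z^{30}(\log Z)^{-2}$.
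\end{lem}

\begin{proof}
This is the order of the number of all $\fc$, so it suffices to show that only
$O(Z^{30}/w)$ are not good. Let $G_\fc$ be the number of points of $\Gamma_\fc$
with $|\alpha|\le w^{48}$. A non-zero $\Delta$ in this range has $O(1)$ divisors
$\fc$. With \eqref{ker}, this gives
\[
\sum_\fc G_\fc\ll Z^{46}+Z^{30}Z^{16}\ll Z^{46}.
\]
Take a smooth non-zero $\Psi_0\ge0$, supported in the unit ball, with
$\widehat\Psi_0\ge0$. By Poisson summation
$G_\fc\gg Z^{16}\sum_{\gamma\in\Gamma_\fc^\vee}\widehat\Psi_0(w^{48}\gamma)$. If
$\fc$ is not good, the multiples of a short vector show that $G_\fc\gg Z^{16}w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
For $\lambda\in\cL$ and $\alpha\in\Lambda$, let $W_\lambda(\alpha)$ be the average
of $N\fc\cdot\mathbf 1_{\Gamma_\fc}(\alpha)$ over the good $\fc$ if
$\Delta(\alpha,\lambda)\ne0$, and $0$ otherwise. It is invariant under
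$\alpha\mapsto\alpha+\lambda$. By Lemma~\ref{good} it is $O((\log Z)^2)$ for
$\alpha\ll X$. We claim that
\begin{equation}\label{reg}
\frac1{|\cL|}\sum_{\lambda\in\cL}\sum_{\alpha\in\Lambda}f(\alpha)(W_\lambda(\alpha)-1)
\ll X^\ve w^{-1/2}Z^{54}.
\end{equation}

Fix a real smooth $\Phi$ of compact support which equals $1$ on the ball of radius
$2$, and put $V_\lambda(\alpha)=\Phi(\alpha/X)(W_\lambda(\alpha)-1)$. Write
$\widehat f(\theta)=\sum_{\alpha\in\Lambda}f(\alpha)e(\theta\cdot\alpha)$, and
similarly $\widehat V_\lambda$. By the invariance of $W_\lambda$, the inner sum in
\eqref{reg} is
\[
\sum_{\alpha\in\Lambda}V_\lambda(\alpha)\,\frac1T\sum_{t=1}^Tf(\alpha+t\lambda)
=\int_{\mathbb R^n/\Lambda^\vee}\widehat f(\theta)\,
\overline{D_\lambda(\theta)\widehat V_\lambda(\theta)}\,d\theta .
\]
Both $f$ and $V_\lambda$ have square sum $O(X^\ve Z^{54})$ on $\Lambda$. By
Cauchy's inequality, Parseval's formula and Lemma~\ref{minor}, the complement of
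$\fM$ contributes an amount admissible in \eqref{reg}.

Now let $\theta\in\fM$, with $r$ as in the definition. By \eqref{ker}, restoring
the terms with $\Delta=0$ to $W_\lambda$ changes $\widehat V_\lambda(\theta)$ by
$O(Z^{30}X^{n/3})$. After this, Poisson summation expresses it as an average over
good $\fc$ of
\[
\frac{X^n}{\det\Lambda}\sum_{\gamma\in\Gamma_\fc^\vee\setminus\Lambda^\vee}
\widehat\Phi\bigl(X(\gamma-\theta)\bigr).
\]
The group $\Gamma_\fc^\vee/\Lambda^\vee$ has order $N\fc$, which is coprime with
$r$. So for each $\gamma$ in the sum $r\gamma\notin\Lambda^\vee$, whence
$\|r\gamma\|\ge w^{-49}$ and
\[
|\gamma-\theta|\ge r^{-1}(w^{-49}-w^{-54})\gg w^6/X .
\]
The points $\gamma$ are also $w^{-49}$-separated, so the sum is negligible. Thus
$\widehat V_\lambda\ll Z^{30+56/3}$ on $\fM$. Since
$\int_\fM|\widehat f|\ll(Z^{54}\cdot wZ^{-52})^{1/2}$, the set $\fM$ contributes
$O(Z^{50})$. This proves \eqref{reg}.

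Using the invariance once more, we have
\[
\sum_{\alpha\in\Lambda}f(\alpha)W_\lambda(\alpha)
=\sum_{\alpha\in\Lambda}W_\lambda(\alpha)\,\frac1H\sum_{t=1}^Hf(\alpha+t\lambda),
\]
and the non-zero terms on the right come from factorable triples. An integer
coprime with $\fz\fz^-$ lies in exactly one $\Lambda(u)$. One divisible by just
one of $\fz,\fz^-$ lies in none, and one divisible by both is outside the support
of $f$. Hence
\[
\sum_\alpha f(\alpha)=\sum_u\sum_{\alpha\in\Lambda(u)}f(\alpha)+O(X^n/Z).
\]
We apply \eqref{reg} for each of the $O(Z^2)$ classes $u$, take absolute values
and average over $\fz\in\cZ$. The proposition follows.
\end{proof}

\section{Coincidences of Residues}\label{S4}

For an ideal $\fc$ and a class $\xi$ modulo $\fc^*$, let $m(\fc,\xi)$ be the number
of triples $(\fz,\lambda,\alpha)$ with
\[
(\fc,\lambda\lambda'\fz\fz'\fz^-)=1,\qquad\fc\mid\Delta(\alpha,\lambda),\qquad
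\alpha\equiv\xi\lambda\bmod\fc^*.
\]
The first condition makes $\fc^*$ coprime with $\lambda\fz\fz^-$. We show that in
mean square the triples are spread among these classes as well as their number
permits.

\begin{prop}\label{spread}
For any fixed $C$ we have
\[
\sum_{N\fc\le CZ^{30}}N\fc^*\sum_{\xi\bmod\fc^*}m(\fc,\xi)^2\ll X^\ve Z^{120}.
\]
\end{prop}

\begin{proof}
Let $(\fz,\lambda,\alpha)$ and $(\tilde\fz,\tilde\lambda,\tilde\alpha)$ be counted
by the same $m(\fc,\xi)$. Put $\fg=(\lambda,\tilde\lambda)$ and
$\gamma=\alpha\tilde\lambda-\tilde\alpha\lambda$. Then $\gamma\in\fg\fc^*$ and
$|\gamma|\ll XY$.

Fix $\fc,\fz,\tilde\fz,\lambda,\tilde\lambda,\gamma$. Then $\alpha$ lies in at most
$N\fg$ classes modulo $\lambda$, and it determines $\tilde\alpha$. Two solutions
$(\alpha,\tilde\alpha)$ in the same class differ by
$(\lambda\beta,\tilde\lambda\beta)$, where $|\beta|\ll X/Y=w^{51}$ and
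$\beta-\beta'$ is divisible by each of $\fc$, $\fz^2$, $\tilde\fz^2$. So there are
at most $N\fg\cdot I(\fc,\fz,\tilde\fz)$ solutions, where $I$ is the number of
such $\beta$. We sum $I$ over $\fc$, using the divisor bound and
Lemma~\ref{index} for $\beta\ne\beta'$, and \eqref{ker} for $\beta=\beta'$. This
gives
\begin{equation}\label{Isum}
\sum_\fc I(\fc,\fz,\tilde\fz)\ll\frac{X^\ve Z^{51}}{N(\fz^2\cap\tilde\fz^2)}+Z^{30}Z^{17}
\ll X^\ve\begin{cases}Z^{47},&\fz\ne\tilde\fz,\\ Z^{49},&\fz=\tilde\fz.\end{cases}
\end{equation}

Next fix $\fc,\fz,\tilde\fz,\lambda$, and let $P$ be the sum of $N\fg$ over the
pairs $(\tilde\lambda,\gamma)$ that occur. For each $\fg\mid\lambda$ there are
$O(Z^5/N\fg)$ directions $\tilde\lambda$ divisible by $\fg$. So the terms with
$\gamma=0$ contribute $O(X^\ve Z^5)$, which is $O(X^\ve Z^{65}/N\fc^*)$ because
$N\fc^*\ll Z^{60}$. For each $\fg\mid\lambda$ there are
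$O(Z^{61}/(N\fg\,N\fc^*))$ non-zero $\gamma$, and for each of them $O(Z^5)$
directions $\tilde\lambda$. Hence
\begin{equation}\label{P1}
P\ll X^\ve Z^{66}/N\fc^*.
\end{equation}

When $\fz=\tilde\fz$ we can do better. The identity
\[
\gamma\lambda'\tilde\lambda'-\gamma'\lambda\tilde\lambda
=\tilde\lambda\tilde\lambda'\Delta(\alpha,\lambda)
-\lambda\lambda'\Delta(\tilde\alpha,\tilde\lambda)
\]
shows that the left side is divisible by $\fz^2$. So $\fz$ divides both or neither
of $\gamma,\gamma'$. In the first case $\gamma\in\fz\fz^-\fg\fc^*$, which saves a
factor $Z^2$ in the number of non-zero $\gamma$. In the second case
$\tilde\lambda$ lies in a lattice $\Lambda(u)$ determined by $\gamma$ and
$\lambda$, which saves a factor $Z^2$ in the number of $\tilde\lambda$. Together
with the terms $\gamma=0$, this gives
\begin{equation}\label{P2}
P\ll X^\ve Z^{65}/N\fc^*\qquad\text{if }\fz=\tilde\fz .
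\end{equation}

Finally we sum over $\lambda$, $\fz$ and $\tilde\fz$. By \eqref{Isum}, \eqref{P1}
and \eqref{P2} the total is
\[
\ll X^\ve Z^5\bigl(Z^2\cdot Z^{66}\cdot Z^{47}+Z\cdot Z^{65}\cdot Z^{49}\bigr)
\ll X^\ve Z^{120}.\qedhere
\]
\end{proof}

\section{Character Sums along Walks}\label{S5}

A \emph{label} is a pair $\omega=(\fe,b)$ with $\fe\in\cE$ and $b\in\cO/\fe$, and
we put $\chi_\omega(t)=\bigl(\frac{b+t}{\fe}\bigr)$. Consider a finite bipartite
multigraph with vertex classes $\cV_1,\cV_2$. Each vertex $v$ carries a number
$d(v)>0$ and a function $\phi_v:\{1,\dots,H\}\to[-1,1]$. Each edge $j$ carries a
weight $\mu_j\ge0$, a label $\omega_j$ and a real frequency $\vartheta_j$. If $j$
joins $v_1\in\cV_1$ to $v_2\in\cV_2$, let
\[
S_j=\frac1H\sum_{t=1}^He(\vartheta_jt)\,\phi_{v_1}(t)\,\chi_{\omega_j}(t)\,\phi_{v_2}(t).
\]

\begin{prop}\label{walk}
Suppose that $|\cV_1|\ll Z^{58}$ and $\sum_vd(v)\ll X^\ve$. Suppose that the edges
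at each vertex $v$ have total weight at most $d(v)$, and that those with any one
label have total weight at most $\kappa Z^{-2}d(v)$. Then
\[
\sum_j\mu_j|S_j|\ll X^\ve w^{-1/24}\kappa^{1/(6n)}.
\]
\end{prop}

We take $L=150$ and $r=3n$, so that $H^r\asymp Z^L$.

\begin{lem}\label{weil}
For any function $\phi$ with $|\phi|\le1$ we have
\[
\sum_{\omega_1,\dots,\omega_{2L}}\ \max_{\vartheta}\Bigl|\frac1H\sum_{t=1}^H
e(\vartheta t)\phi(t)\chi_{\omega_1}(t)\cdots\chi_{\omega_{2L}}(t)\Bigr|^{2r}
\ll HZ^{3L}.
\]
\end{lem}

\begin{proof}
A trigonometric polynomial $Q$ of degree at most $H$ satisfies
$\max|Q|^{2r}\ll H\int_0^1|Q|^{2r}$, by Bernstein's inequality. So it suffices to
prove the bound $O(Z^{3L})$ for each fixed $\vartheta$. On expanding the power, the
sum is at most
\[
H^{-2r}\sum_{t_1,\dots,t_{2r}}\Bigl|\sum_{\fe\in\cE}\sum_{b\bmod\fe}
\leg{(b+t_1)\cdots(b+t_{2r})}{\fe}\Bigr|^{2L}.
\]
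There are $O(H^r)$ tuples in which every value occurs an even number of times, and
for these the inner double sum is $O(Z^2)$. For any other tuple, distinct values
$t_i$ remain distinct modulo all but $O(1)$ of the primes $\fe$, since
$H\le Z^{17}$. Apart from those primes the polynomial has a root of odd
multiplicity, and the sum over $b$ is $O(Z^{1/2})$ by Weil's bound
\cite[Chapter 11]{IK}. The double sum is then $O(Z^{3/2})$. The total is
$O(H^{-r}Z^{4L}+Z^{3L})=O(Z^{3L})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{walk}]
Call the sum $\Sigma$, and choose $c_j$ of modulus one with $c_jS_j=|S_j|$. For
each $t$ define a $\cV_1\times\cV_2$ matrix by
\[
A_t(v_1,v_2)=\bigl(d(v_1)d(v_2)\bigr)^{-1/2}
\sum_{j\ \mathrm{joins}\ v_1,v_2}\mu_jc_je(\vartheta_jt)\chi_{\omega_j}(t).
\]
Let $\mathbf a_t$ and $\mathbf b_t$ be the real vectors with entries
$d(v)^{1/2}\phi_v(t)$, indexed by $\cV_1$ and $\cV_2$. Their norms are $O(X^\ve)$,
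and $\Sigma=H^{-1}\sum_t\mathbf a_t^{\top}A_t\mathbf b_t$. By Cauchy's inequality,
and then Jensen's inequality for the spectral measure of the positive
semi-definite matrix $A_tA_t^*$,
\[
|\mathbf a_t^{\top}A_t\mathbf b_t|^{2L}\le\|\mathbf b_t\|^{2L}\|\mathbf a_t\|^{2L-2}\,
\mathbf a_t^{\top}(A_tA_t^*)^L\mathbf a_t .
\]
We average over $t$ and expand the matrix power. This gives
\begin{equation}\label{walks}
\Sigma^{2L}\ll X^\ve\sum_Wp(W)|S(W)| .
\end{equation}
Here $W$ runs over the walks $v_0,j_1,v_1,\dots,j_{2L},v_{2L}$ starting in $\cV_1$,
and
\[
p(W)=d(v_0)\prod_{i=1}^{2L}\frac{\mu_{j_i}}{d(v_{i-1})},\qquad
S(W)=\frac1H\sum_{t=1}^He(\vartheta_Wt)\phi_{v_0}(t)\phi_{v_{2L}}(t)
\prod_{i=1}^{2L}\chi_{\omega_{j_i}}(t),
\]
with $\vartheta_W$ real. The functions at the intermediate vertices have
disappeared.

Summing over the edges one step at a time, from the last, we see that the walks
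from $v_0$ have total weight at most $d(v_0)$. In the same way, those with a given
sequence of labels have total weight at most $d(v_0)(\kappa Z^{-2})^{2L}$. For each
starting point and sequence of labels we bound $|S(W)|^{2r}$ by the sum over all
possible endpoints of the maximum over $\vartheta$. Lemma~\ref{weil} gives
\[
\sum_Wp(W)|S(W)|^{2r}\ll X^\ve(\kappa Z^{-2})^{2L}\,|\cV_1|\,HZ^{3L}
\ll X^\ve\kappa^{2L}Z^{58+17-150}.
\]
By H\"older's inequality in \eqref{walks},
$\Sigma\ll X^\ve(\kappa^{2L}Z^{-75})^{1/(4rL)}$. Since $4rL=1800n$, this is the
stated bound.
\end{proof}

\section{The Sum over Integers}\label{S6}

We now prove Theorem~\ref{T2}. After rescaling we may assume that $\cK$ lies in the
unit ball and that $X$ is large. Apply Proposition~\ref{cover} to
$f(\alpha)=s(\alpha)e(\theta\cdot\alpha)\mathbf 1_{X\cK}(\alpha)$. Put
$R=w^{1/26}=X^{1/1456}$. It suffices to show that
\begin{equation}\label{goal}
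Z^{-60}\sum_{\mathrm{factorable}}\Bigl|\frac1H\sum_{t=1}^Hf(\alpha+t\lambda)\Bigr|
\ll X^\ve R^{-1}.
\end{equation}

For each factorable triple choose one pair $\fd_1\in\cD$, $\fe\in\cE$ as in the
definition. In the notation of Lemma~\ref{line}, write
\[
\fD=\fz^2\fd_1\fe\fd_2 .
\]
Then $N\fd_2\ll Z^{61-2-29-1}=Z^{29}$. We shall need the bound
\begin{equation}\label{ell}
\sum_{(\fz,\lambda,\alpha)}\ell\ll X^\ve Z^{60}.
\end{equation}
It holds because, for fixed $\fz$, $\lambda$ and $\fl\mid\lambda$, there are
$O(Z^{54}/N\fl)$ values of $\alpha$ divisible by $\fl$.

We discard four kinds of triples in turn. There are $O(X^\ve Z^{60}/R)$ of each
kind, so their trivial contribution to \eqref{goal} is admissible.

\smallskip
(i) \emph{The segment $\alpha+t\lambda$, $1\le t\le H$, meets both $X\cK$ and its
complement.} Then $\alpha$ is within $O(X/w)$ of the boundary. Each $\Lambda(u)$
has a basis of length $O(w^4)$, so it has $O(Z^{54}/w)$ such points. There are
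therefore $O(Z^{60}/w)$ such triples.

(ii) \emph{One of $\fz,\fz',\fz^-,\fe,\fe',\fe^-$ divides $\fd_2$.} Call this prime
$\fp$; it is coprime with $\lambda\lambda'$. Fix $\fz$ and $\lambda$. In the first
three cases $\fz^2\fp\mid\Delta$, which leaves $O(Z^{53})$ values of $\alpha$ by
Lemma~\ref{index}. In the others $\fz^2\fe\fp\mid\Delta$, which leaves $O(Z^{52})$
values for each $\fe$. There are $O(Z^{59})$ such triples.

(iii) \emph{We have $\ell>R$.} Here the count follows from \eqref{ell}.

(iv) \emph{For $\fc=\fd_1\fe$ or $\fc=\fd_2\fe$ we have
$m(\fc,\xi)>RZ^{60}/N\fc^*$, where $\xi=\alpha/\lambda$.} After (ii), the triple is
itself counted by $m(\fc,\xi)$. So the number of such triples is
\[
\ll\sum_{N\fc\ll Z^{30}}\sum_\xi m(\fc,\xi)\cdot\frac{m(\fc,\xi)N\fc^*}{RZ^{60}}
\ll\frac{X^\ve Z^{60}}R
\]
by Proposition~\ref{spread}.

\smallskip
Segments which miss $X\cK$ contribute nothing. Each remaining triple becomes an
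edge $j$ of weight $\mu_j=\ell^{1/2}Z^{-60}$, with ends and label
\[
v_1=(\fd_1,\ \xi\bmod\fd_1^*),\qquad v_2=(\fd_2,\ \xi\bmod\fd_2^*),\qquad
\omega_j=(\fe,\ \xi\bmod\fe).
\]
Let $\cV_1$ and $\cV_2$ be the sets of ends that occur, regarded as disjoint. For
$v=(\fd,\xi)$ put $\phi_v(t)=\bigl(\frac{\xi+t}{\fd}\bigr)$.

We apply Lemma~\ref{line} on the segment. The factor
$\bigl(\frac{\xi+t}{\fz}\bigr)^2$ equals $1$ except for $O(1+H/Z)$ values of $t$.
The function $g$ has period $8\ell$, so by Parseval's formula the absolute values
of its Fourier coefficients have sum at most $(8\ell)^{1/2}$. Hence, for a suitable
frequency $\vartheta_j$,
\[
\Bigl|\frac1H\sum_{t=1}^Hf(\alpha+t\lambda)\Bigr|\ll\ell^{1/2}|S_j|+w^{-1}.
\]
It remains to bound $\sum_j\mu_j|S_j|$, and for this we check the hypotheses of
Proposition~\ref{walk}.

Since $\xi-\xi'=\Delta/(\lambda\lambda')$, the residue at a vertex $(\fd,\xi)$ lies
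in $\cO_\fd/\fd^*$. For $\fd\in\cD$ this group has order $N\fd$, so
$|\cV_1|\ll Z^{58}$. For $v=(\fd,\xi)$ define
\[
d(v)=\frac1{N\fd^*}+\sum_{j\ \mathrm{at}\ v}\mu_j .
\]
Then \eqref{ell} and Lemma~\ref{dens} give
\[
\sum_vd(v)\ll\sum_{N\fd\ll Z^{29}}[\cO:\cO_\fd]^{-1}+\sum_j\mu_j\ll X^\ve .
\]

Finally, consider the edges at $v=(\fd,\xi)$ with a given label $(\fe,b)$, assuming
there are some, and put $\fc=\fd\fe$. By (ii), $\fd$ is coprime with
$\fe\fe'\fe^-$. So $\fd^*$, $\fe$ and $\fe^-$ are pairwise coprime, with product
$\fc^*$. The label determines $\alpha/\lambda$ modulo $\fe^-$ as well as modulo
$\fe$, because $(\alpha/\lambda)'\equiv\alpha/\lambda\equiv b\bmod\fe$. Therefore
all these edges are counted by a single value of $m(\fc,\cdot)$. By (iii) and (iv)
their total weight is at most
\[
R^{1/2}Z^{-60}\cdot\frac{RZ^{60}}{N\fc^*}\le\frac{R^{3/2}}{Z^2N\fd^*}
\le R^{3/2}Z^{-2}d(v).
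\]
Proposition~\ref{walk} applies with $\kappa=R^{3/2}$. As $n\ge3$, we obtain
\[
\sum_j\mu_j|S_j|\ll X^\ve w^{-1/24}R^{1/12}=X^\ve R^{-1}.
\]
This proves \eqref{goal}, and with it Theorem~\ref{T2}.

\section{From Integers to Primes}\label{S7}

Choose two split primes in each narrow ideal class, all with different norms. Let
$F$ be a fixed positive integer divisible by $8$, by these norms and by the modulus
of $\psi$. For $\fn$ coprime with $F$, let $a_\fn$ be the sum of
$\psi(\alpha)s(\alpha)$ over the totally positive generators $\alpha$ of $\fn$
modulo $\cU^2$. Otherwise let $a_\fn=0$. The sequence is bounded. Put
\[
S(x)=\sum_{N\fn\le x}a_\fn\Lambda(\fn),\qquad
A_\fd(x)=\sum_{N\fn\le x,\ \fd\mid\fn}a_\fn,\qquad
B(M,N)=\sum_{N\fa\le M}\sum_{N\fb\le N}u_\fa v_\fb a_{\fa\fb},
\]
where $\Lambda$ now denotes the von Mangoldt function. We use Proposition 5.1 of
\cite{FIMR}, valid in any number field, in the following form. For
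$2\le y\le x^{1/2}$,
\begin{equation}\label{vaughan}
S(x)\ll x^\ve\Bigl(\sum_{N\fd\le y^2}|A_\fd(x_1)|+|B(M,N)|+\frac xy\Bigr)
\end{equation}
for some $x_1\le x$, some $M,N\ll x/y$ with $MN=2x$, and some coefficients
$|u_\fa|,|v_\fb|\le1$.

The usual fundamental domain for $\cU^2$ is a cone, and its part of norm at most
$1$ is a set $\cK$ of the kind in Theorem~\ref{T2}; see
\cite[Chapter VI, \S3]{La}. We split the generators into classes modulo $F$, and
detect both the class and the divisibility by $\fd$ with additive characters.
Theorem~\ref{T2} with $X=x^{1/n}$ then gives, uniformly in $\fd$,
\begin{equation}\label{typeI}
A_\fd(x)\ll x^{1-\vartheta+\ve},\qquad\vartheta=\frac1{1456n}.
\end{equation}

The bilinear estimate of \cite{FIMR} saves the power $1/(6n)$ of the shorter
variable. That would cost us a factor $n$, so we need the following version.

\begin{prop}\label{bil}
Let $M_0=\min(M,N)$ and $N_0=\max(M,N)$. If $k$ is a fixed positive integer with
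$N_0^k\ge M_0^4$, then $B(M,N)\ll(MN)^{1+\ve}M_0^{-1/(2k)}$.
\end{prop}

\begin{proof}
By symmetry let $M\le N$. We may restrict $\fa$ and $\fb$ to be coprime with $F$
and to lie in fixed, mutually inverse narrow classes. With two different primes
$\fA,\fB$ from our list, write
\[
\fa\fA=(\alpha),\qquad\fb\fB=(\beta),\qquad\fA\fB=(\gamma).
\]
Here $\alpha,\beta,\gamma\succ0$, and we fix one generator for each $\fa$ and each
$\fb$, with $|\alpha|\ll M^{1/n}$ and $|\beta|\ll N^{1/n}$. The generators counted
in $a_{\fa\fb}$ are the $\alpha\beta/\gamma$, for finitely many choices of
$\gamma$, and we fix one choice. As in (3.8) of \cite{FIMR},
\[
s(\alpha\beta/\gamma)=\leg{\alpha\beta\gamma}{\fa'\fb'}
=\leg{\alpha\gamma}{\fa'}\leg{\alpha}{\fB'}\cdot
\leg{\beta\gamma}{\fb'}\leg{\beta}{\fA'}\cdot
\leg{\alpha}{\beta'}\leg{\beta}{\alpha'} .
\]
By quadratic reciprocity
$\bigl(\frac\alpha{\beta'}\bigr)=\bigl(\frac{\alpha^-}\beta\bigr)
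=\pm\bigl(\frac\beta{\alpha^-}\bigr)$, with a sign depending only on $\alpha$ and
$\beta$ modulo $8$. We fix their classes modulo $F^2$, which also fixes
$\psi(\alpha\beta/\gamma)$. We are left with a bounded number of sums
\[
B_0=\sum_\alpha\sum_\beta u_\alpha v_\beta\leg{\beta}{\alpha'\alpha^-},\qquad
|u_\alpha|,|v_\beta|\le1 .
\]

By H\"older's inequality,
\[
|B_0|^k\ll M^{k-1}\sum_\alpha\epsilon_\alpha\sum_{|\eta|\ll N^{k/n}}
c_\eta\leg{\eta}{\alpha'\alpha^-},
\]
where $|\epsilon_\alpha|=1$ and $c_\eta\ll N^\ve$. Apply Cauchy's inequality in
$\eta$ with a non-negative Schwartz majorant $\Psi$, chosen so that $\widehat\Psi$
is supported in a sufficiently small ball. Writing $\fq=(\alpha_1\alpha_2)$, we get
\[
|B_0|^{2k}\ll M^{2k-2}N^{k+\ve}\sum_{\alpha_1,\alpha_2}
\Bigl|\sum_{\eta\in\cO}\Psi(\eta N^{-k/n})\leg{\eta}{\fq'\fq^-}\Bigr|.
\]
The modulus $\fq'\fq^-$ has norm $O(M^4)$, which is $O(N^k)$. So by Poisson
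summation the inner sum vanishes unless $\fq'\fq^-$ is a square. If an unramified
rational prime divides $N\fq$ exactly once, then $\fq$ has a single prime factor
$\fp$ above it. This $\fp$ is split, so $\fp'\ne\fp^-$ and $\fq'\fq^-$ is not a
square. Thus we need only consider $N\fq$ squarefull apart from ramified primes,
which happens for $O(M^{1+\ve})$ pairs $\alpha_1,\alpha_2$. Hence
$|B_0|^{2k}\ll M^{2k-1}N^{2k}(MN)^\ve$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1} and Corollary~\ref{C1}]
In \eqref{vaughan} we have $M_0\gg y$. If $M_0^4\le N_0$ we take $k=1$ in
Proposition~\ref{bil}. Otherwise $M_0>x^{1/5}$ and we take $k=4$. With
\eqref{typeI} this gives
\[
S(x)\ll x^\ve\bigl(y^2x^{1-\vartheta}+xy^{-1/2}+x^{39/40}\bigr).
\]
The choice $y=x^{2\vartheta/5}$ yields $S(x)\ll x^{1-\vartheta/5+\ve}$, and
$\vartheta/5=1/(7280n)$. Higher prime powers and the primes dividing $F$ contribute
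$O(x^{1/2+\ve})$, and partial summation removes the logarithms. This proves
Theorem~\ref{T1}.

The first part of the corollary follows on taking $\psi=1$, or $\psi$ the
characteristic function of the orbit of a residue class under $\cU^2$. For the
cubic fields of \cite{FIMR} and these $\psi$, Proposition 6.1 of that paper gives
\eqref{typeI} unconditionally with $\vartheta=1/288$, once $F$ is taken to be a
multiple of the constant required there. The same argument then gives
$\nu=1/1440$.
\end{proof}

\section{Two Remaining Questions}\label{S8}

One expects square-root cancellation in \eqref{main}. A more modest aim is an
exponent $\nu>0$ independent of the degree, and we have not been able to obtain
one. The bilinear estimate is no obstacle, and neither is the length of the walks.
The loss occurs in Proposition~\ref{cover}, where we take absolute values on
segments with fewer than $x^{1/n}$ points. To go beyond the order $1/n$ one would
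have to find cancellation between different segments.

The other question is the joint distribution of several spins, raised in Section 11
of \cite{FIMR} and answered conditionally in \cite{KM2}. For a product of spins the
modulus on a segment is a product of several determinants $\Delta$, while the
number of segments stays the same. The surplus on which Sections~\ref{S4}
and~\ref{S5} depend is then lost, and our method gives nothing.

\begin{thebibliography}{FIMR}

\bibitem[Bu]{Bu} D. A. Burgess, On character sums and $L$-series II,
Proc. London Math. Soc. (3) 13 (1963), 524--536.

\bibitem[FU]{FU} M. Fischer and P. V. Uttenthal, The spin of prime ideals and
level-raising of even Galois representations, arXiv:2512.14901.

\bibitem[FIMR]{FIMR} J. B. Friedlander, H. Iwaniec, B. Mazur and K. Rubin,
The spin of prime ideals, Invent. Math. 193 (2013), 697--749; arXiv:1110.6331.

\bibitem[GL]{GL} L. Goldmakher and B. Louvel, A quadratic large sieve inequality
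over number fields, arXiv:1112.1642.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, Analytic Number Theory,
Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[KM1]{KM1} P. Koymans and D. Milovic, On the $16$-rank of class groups of
$\mathbb Q(\sqrt{-2p})$ for primes $p\equiv1\bmod4$, arXiv:1705.05505.

\bibitem[KM2]{KM2} P. Koymans and D. Milovic, Joint distribution of spins,
Duke Math. J. 170 (2021); arXiv:1809.09597.

\bibitem[La]{La} S. Lang, Algebraic Number Theory, 2nd ed.,
Grad. Texts in Math. 110, Springer, 1994.

\bibitem[MRT]{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, Fourier uniformity of
bounded multiplicative functions in short intervals on average,
Invent. Math. 220 (2020), 1--58.

\end{thebibliography}
\end{document}
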